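\documentclass[reqno,11pt]{amsart}

\usepackage{amssymb,amsmath,amsthm}
\usepackage{a4wide}
\usepackage[shortlabels]{enumitem}
\usepackage[colorlinks=true, citecolor=blue]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{pro}[thm]{Proposition}
\numberwithin{equation}{section}

\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\inte}{int}
\DeclareMathOperator{\con}{Con}
\newcommand{\R}{\mathbb R}
\newcommand{\Sph}{\mathbb S}
\newcommand{\cX}{\mathcal X}

\begin{document}

\title[Convexity in Ricci limit spaces]{The absence of convex functions and convex sets in generic Ricci limit spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
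We prove that, for $n\ge3$, a generic non-collapsed limit of closed $n$-manifolds with Ricci curvature bounded from below carries no non-constant semiconvex function, not even locally. For $n\ge 4$ its only proper closed convex subsets are points, segments and circles, so that no point has a small convex neighborhood. This happens although all of its tangent cones are Euclidean. The statement on functions also holds for some collapsed limits of Ricci-flat four-manifolds. The proofs rely on sharp singular points at which the slope of every semiconvex function has to vanish.
\end{abstract}

\maketitle

\section{Introduction}

\subsection*{Background}

Much of the local geometry of spaces with sectional curvature bounded from below is obtained from convexity. Two facts about finite-dimensional Alexandrov spaces are basic, see \cite{Per,Pet}:

\begin{itemize}
\item[-] \emph{There are many semiconcave functions}: the square of every distance function is semiconcave. Gradient flows and Morse theory on these spaces start from here.
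\item[-] \emph{There are many convex sets}: every point is the maximum point of a strictly concave function defined near it, and so it has arbitrarily small closed convex neighborhoods.
\end{itemize}

These concave functions can be lifted to any non-collapsing sequence of manifolds converging to the space with a uniform lower bound on sectional curvature, \cite{Kap}. For a recent use of convex neighborhoods see \cite{LN}.

Under a lower bound on the Ricci curvature, comparison controls only the Laplacian of the distance. Nevertheless there is a substantial theory of convexity on Ricci limit spaces and, more generally, on $\mathsf{RCD}$ spaces. Semiconvexity is related to bounds on the weak Hessian in \cite{Ket,Han,OAI2}. Semiconvex functions generate Lipschitz gradient flows, \cite{Stu2}, and are used to study the Neumann heat flow on domains, \cite{LS}. Convex domains inherit the curvature bound, which is the global-to-local theorem of \cite{AMS}. In all these results the function or the set is part of the assumptions.

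\subsection*{Main results}
This paper is concerned with the corresponding existence problem.

\begin{enumerate}[label=(Q.\arabic*)]
\item\label{q:1} \emph{Does every non-collapsed Ricci limit space carry a non-constant semiconvex (or semiconcave) function, at least on some ball?}
\item\label{q:2} \emph{Do its points, or at least its regular points, have small convex neighborhoods?}
\end{enumerate}

We have not seen these questions recorded as formal conjectures, and as far as we know neither had been answered. We show that both answers are negative, and that the failure is typical.

We use the weak versions of the definitions, which makes the results stronger. A \emph{geodesic} is a minimizing curve of constant speed. Solutions of the geodesic equation will be called \emph{Riemannian geodesics}. A non-empty set $C$ is \emph{convex} if any two of its points are joined by at least one geodesic of the ambient space contained in $C$. A function $f:U\to\R$ on an open set is \emph{semiconvex} if for each point there are a neighborhood $V\subset U$ and $\lambda\ge0$ such that any two points of $V$ are joined by at least one geodesic $\gamma:[0,1]\to U$ with
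\begin{equation}\label{e:conv}
f(\gamma_t)\le(1-t)f(\gamma_0)+tf(\gamma_1)+\frac\lambda2\,t(1-t)\,d(\gamma_0,\gamma_1)^2\qquad\text{for all }t\in[0,1].
\end{equation}

Given $K\in\R$ and $D,v>0$, let $\mathcal M$ be the class of closed connected Riemannian $n$-manifolds with
\[
\Ric>K,\qquad \diam<D,\qquad \vol>v,
\]
and let $\cX=\cX(n,K,D,v)$ be its Gromov-Hausdorff closure. This is a compact metric space. A property holds for \emph{generic} $X\in\cX$ if it holds on a dense $G_\delta$ subset.

\begin{thm}\label{t:fun}
Let $n\ge3$. For generic $X\in\cX$, every lower semicontinuous semiconvex function on a connected open subset of $X$ is constant. Moreover, every tangent cone at every point of $X$ is $\R^n$.
\end{thm}

\begin{thm}\label{t:set}
Let $n\ge4$. For generic $X\in\cX$, every closed convex set $C\ne X$ is isometric to a point, an interval or a circle. In particular, the only closed convex set with non-empty interior is $X$.
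\end{thm}

The restriction $n\ge3$ in Theorem \ref{t:fun} is necessary, since two-dimensional limits are Alexandrov surfaces. Our proof of Theorem \ref{t:set} needs curves of codimension at least three, and we leave \ref{q:2} open for $n=3$. The spaces above are topological manifolds by \cite{CC}. According to the recent preprint \cite{OAI1} they are even locally bi-Lipschitz to $\R^n$.

A non-collapsed limit with a two-sided Ricci bound contains an open dense $C^{1,\alpha}$ Riemannian manifold, \cite{CC}, where semiconvex functions abound. If collapse is allowed, even the Einstein equation is of no help.

\begin{thm}\label{t:flat}
There is a pointed Gromov-Hausdorff limit of complete Ricci-flat four-manifolds, homeomorphic to $\R^3$, in which every lower semicontinuous semiconvex function on a connected open set is constant.
\end{thm}

We record two consequences. The first says that the lifting of concave functions and of convex neighborhoods fails under a lower Ricci bound, even when the limit is a round sphere. The second says that a synthetic Ricci bound cannot in general be localized by restricting the distance to a subset.

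\begin{cor}\label{c:smooth}
Let $(M,g)$ be a closed connected manifold of dimension $n\ge3$ with $\Ric>K$. There are Riemannian manifolds $M_j$ diffeomorphic to $M$, with $\Ric>K$ and converging to $(M,g)$ in the Gromov-Hausdorff sense, such that for every $r>0$:
\begin{enumerate}[(a)]
\item if $o_j\in M_j$ and $f_j:B_r(o_j)\to[0,1]$ are convex, then the oscillation of $f_j$ on $B_{r/2}(o_j)$ tends to $0$;
\item if $n\ge4$ and $C_j\subset M_j$ are closed convex sets, each containing a ball of radius $r$, then $\sup_{M_j}d(\cdot,C_j)\to0$.
\end{enumerate}
\end{cor}

\begin{cor}\label{c:cd}
Let $(X,d)$ be as in Theorem \ref{t:set} and let $\mu$ be a probability measure on $X$ such that $(\supp\mu,d,\mu)$ is a $\mathsf{CD}(K',\infty)$ space for some $K'\in\R$. Then $\supp\mu$ is $X$, a point, an interval or a circle.
\end{cor}

The scheme of the proof comes from De Philippis and N\'u\~nez-Zimbr\'on, \cite{DPNZ}. They call a cone \emph{sharp} if its cross-section has diameter less than $\pi$, and they show that gradients of harmonic functions vanish at points whose tangent cones are sharp. Since such points can be dense, a harmonic function whose gradient has continuous norm may be forced to be constant. We apply this reasoning to the descending slope of a semiconvex function, which is automatically lower semicontinuous. Sharpness alone does not suffice for us: the examples in \cite{DPNZ} are Alexandrov spaces.

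The missing ingredient is due to Colding and Naber, \cite{CN1,CN2}. By slowly pulling back the cross-section of a cone by volume preserving diffeomorphisms, they built a limit space with a point at which angles between geodesics do not exist. The inner part of our metrics, and its curvature computation, are a variant of theirs. Balls around one such point are still convex, so the obstruction only appears when many of them act together. Dense sets of surgeries were used in \cite{HNW,Zhou} to produce topological pathologies in collapsed limits. Convex sets in generic \emph{smooth} manifolds, where small balls are of course convex, are studied in \cite{LP}.

Here is the strategy in more detail. At a sharp point there is positive curvature to spare, and we spend it on twisting the cross-section so that any two rays from the vertex make an arbitrarily small angle at some arbitrarily small scales. A semiconvex function has a derivative along each ray. Twisting forces all these derivatives to agree, and then they cannot be negative. Putting such points on a fine net makes semiconvex functions almost constant. This property is open in $\cX$, so Baire's theorem gives Theorem \ref{t:fun}. The boundary of a convex set can avoid finitely many points, but it cannot avoid a curve that joins the interior to the exterior. For Theorem \ref{t:set} we therefore twist along curves, and we show that the boundary of a convex set cannot cross them obliquely.

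\section{Proof of Theorem \ref{t:fun}}\label{s:fun}

We begin with the construction, which we carry out for points and for curves at the same time. Let $k\ge3$ and let $(\Sph,g_\Sph)$ be the unit sphere of $\R^k$.

\begin{lem}\label{l:path}
There is a smooth path $(\Psi_s)_{s\in\R}$ of volume preserving diffeomorphisms of $\Sph$ such that, with $h_s=\Psi_s^*g_\Sph$:
\begin{enumerate}[(a)]
\item $\Psi_s=\mathrm{id}$ for $s\le0$ and on a sequence of open intervals going to $+\infty$;
\item $\|\partial_sh_s\|_{C^2(h_{s_0})}+\|\partial^2_sh_s\|_{C^2(h_{s_0})}\le1$ whenever $|s-s_0|\le1$;
\item given distinct $\theta_1,\dots,\theta_N\in\Sph$, arbitrary $\omega_1,\dots,\omega_N\in\Sph$ and $\delta>0$, there are arbitrarily large $s$ with $d_\Sph(\Psi_s\theta_i,\omega_i)<\delta$ for all $i$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $G$ be the group of endpoints of smooth volume preserving isotopies starting at the identity. Tangent vectors at finitely many distinct points extend to a divergence free vector field. Hence the orbits of $G$ on $N$-tuples of distinct points are open. Since $\dim\Sph\ge2$, the space of such tuples is connected, so the action is transitive (this is classical, see \cite{Boo}).

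Take a sequence in $G$ every tail of which is $C^0$-dense. For each term, travel from the identity to that term and back, and then rest at the identity for time $2$. This gives (a) and (c). Each trip is a compact family, so running it slowly enough gives (b).
\end{proof}

Let $(M,g)\in\mathcal M$. Let $\Sigma\subset M$ be either a finite set or a finite disjoint union of embedded circles with trivial normal bundle, and assume that its codimension $k$ is at least $3$. Near each component we use Fermi coordinates $(x,z)$ with respect to an orthonormal normal frame. Here $x$ is arclength on $\Sigma$ (absent if $\Sigma$ is finite) and $z=r\theta\in\R^k$, with $\theta\in\Sph$ and $r<3r_0$. The radius $r_0<1/10$ is small and depends only on $g$ and $\Sigma$. With $g_0=dx^2+|dz|^2$, the tensor $g-g_0$ vanishes on $\Sigma$, and $g(\partial_r,\cdot)=g_0(\partial_r,\cdot)=dr$. We call a vector $\xi$ \emph{spherical} if $dx(\xi)=dr(\xi)=0$.

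Fix a smooth non-decreasing function $\chi$, equal to $0$ on $(-\infty,1]$ and to $1$ on $[2,\infty)$. The construction depends on small parameters $\eta,\rho,r_1>0$ and $\sigma\ge0$, with $2\sigma<r_1<\rho/2$. Put
\[
L(r)=\log\frac1r,\qquad s(r)=\log\frac{L(r)}{L(r_1)},\qquad \kappa=1-\frac1{2n}.
\]
We only allow those $\sigma>0$ for which $s(2\sigma)$ lies in one of the intervals of Lemma \ref{l:path}(a). They accumulate at $0$. Let $h(r)=h_{s(r)}$ for $r>2\sigma$ and $h(r)=g_\Sph$ for $r\le2\sigma$, and let
\[
\varphi(r)=r-\rho\,\bigl(1-\chi(2r/\rho)\bigr)\int_0^r\chi(t/\sigma)\bigl(1+L(t)^{-1/2}\bigr)\,dt,
\]
where $\chi(t/0)=1$. Define
\[
\hat g=\begin{cases}dx^2+dr^2+\varphi(r)^2h(r)&\text{if }r\le\rho,\\ g_0+\chi(r/\rho)(g-g_0)&\text{if }r\ge\rho,\end{cases}
\]
and finally
\begin{equation}\label{e:metric}
g'=e^{2\psi}\hat g,\qquad \psi=-\eta\,\bigl(1-\chi(r/r_0)\bigr)(r^2+\sigma^2)^{\kappa/2}.
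\end{equation}
Outside $\{r<2r_0\}$ we set $g'=g$. This metric is smooth on $M\setminus\Sigma$, and it is smooth on $M$ if $\sigma>0$.

\begin{pro}\label{p:ric}
Let $\eta$ be small, let $\rho$ be small depending on $\eta$, and let $r_1$ be small depending on $\rho$. Then, for all allowed $\sigma$, we have $\Ric_{g'}>Kg'$ wherever $g'$ is smooth. Moreover there is $C_0=C_0(g,\Sigma)\ge1$ such that on $\{0<r\le r_0\}$
\begin{equation}\label{e:unif}
-C_0g'\le\partial_xg'\le C_0g',\qquad \Hess_{g'}r(\xi,\xi)\ge\frac1{2r},\qquad|\Hess_{g'}x(\xi,\xi)|\le C_0
\end{equation}
for every $g'$-unit spherical vector $\xi$.
\end{pro}

\begin{proof}
Constants in this proof depend only on $g$, $\Sigma$ and $\chi$. We first show that on $\{0<r\le r_0\}$ the metric $\hat g$ satisfies
\begin{equation}\label{e:hat}
\Ric\ge-\frac C\rho\hat g,\qquad r\Hess r\ge-\frac1{2n}\hat g,\qquad r\Delta r\ge2-\frac1{2n},\qquad r\Hess r(\xi,\xi)\ge\frac34|\xi|^2,
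\end{equation}
the last one for spherical $\xi$.

For $r\ge\rho$, the coefficients of $\hat g-g_0$ in the coordinates $(x,z)$ are $O(r)$, their first derivatives are $O(1)$ and their second derivatives are $O(1/r)$. Hence $\Ric=O(1/r)$ and $r\Hess r=|dz|^2-dr^2+O(r)$. Since $k-1\ge2$, \eqref{e:hat} follows if $r_0$ is small.

For $r\le\rho$, the metric is the product of $dx^2$ and $dr^2+\varphi^2h$. In the second factor the spheres have shape operator
\[
S=\frac{\varphi'}{\varphi}\mathrm{Id}+\frac12h^{-1}h'.
\]
We have $\varphi'=1+O(\rho)$, and $h'=0$ outside $[2\sigma,r_1]$. By Lemma \ref{l:path}, with norms taken with respect to $h$,
\[
\tr(h^{-1}h')=0,\qquad |h'|+|\nabla h'|\le\frac C{rL},\qquad|h''|\le\frac C{r^2L}.
\]
Thus $rS=\mathrm{Id}+O(\rho+1/L(r_1))$, which gives the last three inequalities in \eqref{e:hat}.

On $[\rho/2,\rho]$ we have $\varphi''=O(1)$, so $\Ric=O(1/\rho)$. On $(0,\rho/2]$ the function $\varphi$ is concave and $1-2\rho\le\varphi'\le1$, so $\Ric\ge0$ there outside $[2\sigma,r_1]$. On $[2\sigma,r_1]$ we have $\varphi'\le1-\rho$ and $-\varphi''=\rho/(2rL^{3/2})$. The Riccati, Codazzi and Gauss equations give, for a unit spherical $\xi$,
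\begin{align*}
\Ric(\partial_r,\partial_r)&=-(k-1)\frac{\varphi''}\varphi-\frac14|h'|^2\ge\frac1{r^2}\Bigl(\frac\rho{L^{3/2}}-\frac C{L^2}\Bigr),\\
|\Ric(\partial_r,\xi)|&=\frac12|(\operatorname{div}_hh')(\xi)|\le\frac C{r^2L},\\
\Ric(\xi,\xi)&=\frac{k-2}{\varphi^2}-\bigl\langle(S'+(\tr S)S)\xi,\xi\bigr\rangle\\
&\ge(k-2)\frac{1-\varphi'^2}{\varphi^2}-\frac{\varphi''}\varphi-\frac C{r^2L}\ge\frac1{r^2}\Bigl(\rho-\frac CL\Bigr).
\end{align*}
The last line is where $k\ge3$ and the sharpness of the cone enter. For large $L$ the product $\rho^2L^{-3/2}$ dominates $L^{-2}$. So this form is positive if $r_1$ is small, and \eqref{e:hat} is proved.

Now let $\varrho=(r^2+\sigma^2)^{1/2}$. On $\{0<r\le r_0\}$, with derivatives taken with respect to $\hat g$,
\[
-\Hess\psi=\eta\kappa\varrho^{\kappa-2}\Bigl[\Bigl(1+(\kappa-2)\frac{r^2}{\varrho^2}\Bigr)dr^2+r\Hess r\Bigr],\qquad|d\psi|^2\le\eta^2\varrho^{\kappa-2}.
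\]
By \eqref{e:hat}, the form in square brackets is at least $-\hat g/n$ and has trace at least $2-1/n$. Therefore, for small $\eta$,
\[
\Ric_{g'}=\Ric_{\hat g}-(n-2)(\Hess\psi-d\psi^2)-\bigl(\Delta\psi+(n-2)|d\psi|^2\bigr)\hat g\ge\Ric_{\hat g}+\frac\eta2\varrho^{\kappa-2}\hat g.
\]
For $2\rho\le r\le r_0$ we have $\hat g=g$ and $|\psi|\le\eta$, so $\Ric_{g'}>Kg'$ if $\eta$ is small. The same holds outside $\{r<r_0\}$, where $g'\to g$ in $C^2$ as $\eta\to0$. For $r\le2\rho$ we get
\[
\Ric_{g'}\ge\Bigl(\frac\eta2(3\rho)^{\kappa-2}-\frac C\rho\Bigr)\hat g\ge(|K|+1)\hat g
\]
if $\rho$ is small, because $\kappa<1$. When $\sigma>0$ this extends to $\Sigma$ by continuity.

Finally, $\partial_x\hat g$ and $\Hess_{\hat g}x$ vanish for $r\le\rho$ and are bounded for $r\ge\rho$. On spherical vectors, the conformal change leaves $\Hess x$ unchanged and adds $\psi'\hat g$ to $\Hess r$, with $|\psi'|\le\eta/r$. This proves \eqref{e:unif}.
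\end{proof}

From now on the parameters are as in Proposition \ref{p:ric}. When $\sigma=0$ we say that $g'$ is \emph{twisted along $\Sigma$}. Each $h_s$ is isometric to $g_\Sph$, so the sphere $\{x=x_0,\ r=a\}$ has intrinsic diameter at most $4a$ for small $a$. Also, $x$ and $r$ are locally Lipschitz with uniform constants, and $\partial_x,\partial_r$ are bounded. Hence the completion of $(M\setminus\Sigma,g')$ is a compact geodesic space, which we identify with $M$.

\begin{lem}\label{l:dist}
As $\eta,\rho\to0$, the distances of the twisted metrics converge uniformly to $d_g$, and the resulting spaces eventually belong to $\cX$.
\end{lem}

\begin{proof}
We treat two limits $g_j\to g_\infty$ together: the one in the statement, and $\sigma\to0$ with the other parameters fixed. In both cases the convergence is smooth on compact subsets of $M\setminus\Sigma$. Given $\delta>0$, there is $b>0$ such that $|dx|,|\partial_x|,|dr|,|\partial_r|\le1+\delta$ on $\{r\le b\}$, both for $g_\infty$ and for $g_j$ with $j$ large.

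Let $a<b/2$. Take a curve in $M\setminus\Sigma$ with endpoints outside $\{r<a\}$, of length $\ell$ in one of these two metrics. At most $1+C\ell/b$ of its maximal subarcs in $\{r<b\}$ meet $\{r<a\}$. In each of them, replace the part between the first and the last point of $\{r=a\}$ by a path in $\{r=a\}$ which moves first in $x$ and then in $\theta$. The new curve avoids $\{r<a\}$. For large $j$, its length in the other metric is at most $(1+\delta)^2\ell+4a(1+C\ell/b)$. Every point is within $2a$ of the complement of $\{r<a\}$. Letting $j\to\infty$, then $a\to0$ and then $\delta\to0$, we obtain uniform convergence of the distances.

In particular a twisted metric is a limit of smooth metrics with $\Ric>K$. If $\eta,\rho,\sigma$ are small these have diameter less than $D$. They have volume greater than $v$, being close to $g$ outside a thin tube.
\end{proof}

Let $g'$ be twisted, let $p\in\Sigma$ have coordinate $x=0$, and let $r_N\to0$. In the coordinates
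\begin{equation}\label{e:blow}
\bigl(x/r_N,\ r/r_N,\ \Psi_{s(r_N)}\theta\bigr)
\end{equation}
the metrics $r_N^{-2}g'$ converge in $C^2_{\rm loc}(\{r>0\})$ to $dx^2+dr^2+(1-\rho)^2r^2g_\Sph$. This follows from Lemma \ref{l:path}(b), because $s(r_Nr)-s(r_N)\to0$ in $C^2_{\rm loc}$. Near $\Sigma$ the metric is a product up to a factor tending to $1$. So the tangent cone at $p$ is
\begin{equation}\label{e:cone}
\R^{n-k}\times\con\bigl(\Sph,(1-\rho)^2g_\Sph\bigr),
\end{equation}
and its second factor is sharp.

Let us call a point $p$ of a geodesic space \emph{critical} if every bounded, lower semicontinuous, semiconvex function $f$ defined near $p$ has zero descending slope there, that is,
\[
\liminf_{y\to p}\frac{f(y)-f(p)}{d(y,p)}\ge0.
\]
The next result plays the role that \cite[Theorem 1.1]{DPNZ} has for harmonic functions.

\begin{pro}\label{p:crit}
If $g'$ is twisted along a finite set $\Sigma$, then every $p\in\Sigma$ is critical.
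\end{pro}

\begin{proof}
Near $p$ we have $g'=dt^2+e^{2\psi}\varphi^2h$, where $t=\int_0^re^\psi$ is the distance from $p$. The radial curves are the only short geodesics issuing from $p$. The shape operator of the distance spheres is $(\mathrm{Id}+o(1))/t$. Hence on a small punctured ball $B_{t_0}(p)\setminus\{p\}$,
\[
\Hess t\ge\frac{g'-dt^2}{2t},\qquad\text{and so}\qquad\Hess t^2\ge g'.
\]
By the second inequality, a Riemannian geodesic contained in $B_T(p)\setminus\{p\}$, $T\le t_0$, has length at most $3T$. By the first, along a unit speed Riemannian geodesic $t$ is convex, and $t(1-\dot t^2)$ is non-decreasing while $\dot t\le0$. Thus a non-radial Riemannian geodesic stays away from $p$, and it extends in both directions until it leaves $B_{t_0}(p)$.

Let $f$ be as in the definition, and decrease $t_0$ so that \eqref{e:conv} holds with $V=B_{t_0}(p)$. Short arcs of Riemannian geodesics are the unique geodesics between their endpoints. So $f(\gamma(\tau))+\lambda\tau^2/2$ is convex along every unit speed Riemannian geodesic $\gamma$ in the punctured ball. Since $f$ is bounded and non-radial geodesics extend, $f$ is $\Lambda$-Lipschitz along all non-radial ones inside $B_{t_0/2}(p)$, for some $\Lambda$. A radial segment is approximated by broken non-radial ones with the same endpoints. Hence $f$ is locally $\Lambda$-Lipschitz on $B_{t_0/2}(p)\setminus\{p\}$, and it has a limit at $p$. This limit is at least $f(p)$ by semicontinuity, and at most $f(p)$ by \eqref{e:conv} along a ray.

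The quotient
\[
q(t,\theta)=\frac{f(t,\theta)-f(p)}t+\frac{\lambda t}2
\]
is therefore bounded, continuous in $\theta$ and non-decreasing in $t$. Let $q(\theta)$ be its limit as $t\to0$. Moving inside a distance sphere, and using $e^\psi\varphi\le t$, we find
\[
|q(t,\theta)-q(t,\theta')|\le\Lambda\,d_\Sph(\Psi_{s(r)}\theta,\Psi_{s(r)}\theta').
\]
By Lemma \ref{l:path}(c) the right hand side tends to $0$ along a sequence $r\to0$. So $q(\theta)$ is a constant $q_0$, and by Dini's theorem the convergence is uniform.

It remains to see that $q_0\ge0$. Otherwise $f\le f(p)+q_0T/2$ on $\partial B_T(p)$ for all small $T$. Each $y\in B_T(p)\setminus\{p\}$ lies on a non-radial Riemannian geodesic of length at most $3T$ with both ends on $\partial B_T(p)$. Hence $f(y)\le f(p)+q_0T/2+2\lambda T^2$. Letting $y\to p$ gives a contradiction for small $T$.
\end{proof}

We now express non-constancy in a form that passes to limits. Let $R,\delta>0$. We say that a proper geodesic space $X$ has an \emph{$(R,\delta)$-drop} at $o\in X$ if there are a lower semicontinuous $f:X\to[0,1]$, a point $y\in\overline B_R(o)$ and $c\in[0,1]$ such that:
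\begin{itemize}
\item[-] any two points of $B_{2R}(o)$ are joined by a geodesic satisfying \eqref{e:conv} with $\lambda=1$;
\item[-] $f(y)\le c$, while $f\ge c+\delta$ on $B_\delta(o)$.
\end{itemize}

\begin{lem}\label{l:drop}
For proper geodesic spaces the following hold.
\begin{enumerate}[(a)]
\item If $(X_j,o_j)\to(X,o)$ in the pointed Gromov-Hausdorff sense and each $X_j$ has an $(R,\delta)$-drop at $o_j$, then $X$ has one at $o$.
\item Let $0<\tau<\min\{\delta,R,\delta/(14R)\}$. If every point of $\overline B_R(o)$ is within distance $\tau$ of a critical point, there is no $(R,\delta)$-drop at $o$.
\item If $X$ has no $(R,\delta)$-drop with $R,\delta$ rational, then every lower semicontinuous semiconvex function on an open subset of $X$ is locally constant.
\end{enumerate}
\end{lem}

\begin{proof}
(a) Along a subsequence, the points $y_j$, the numbers $c_j$ and the epigraphs of the $f_j$ in $X_j\times[0,1]$ converge. The limit set is the epigraph of a lower semicontinuous function $f$. Thus $f(z)\le\liminf f_j(z_j)$ whenever $z_j\to z$, and each $z$ is the limit of some $z_j$ with $f_j(z_j)\to f(z)$. This gives the second condition. For the first, approximate the two points by sequences of the latter kind and take a limit of the corresponding geodesics.

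(b) Suppose that $f$ has zero descending slope at $p$ and that \eqref{e:conv} holds on a geodesic from $p$ to $z$. Subtracting $f(p)$, dividing by $t$ and letting $t\to0$ gives
\begin{equation}\label{e:min}
f(p)\le f(z)+\frac\lambda2d(p,z)^2.
\end{equation}
Given a drop, divide a geodesic from $o$ to $y$ into $N\le R/\tau+1$ pieces of length at most $\tau$. Choose critical points $p_0,\dots,p_N$ within $\tau$ of the division points. They lie in $B_{2R}(o)$, and $p_0\in B_\delta(o)$. Applying \eqref{e:min} along the chain $p_0,\dots,p_N,y$ we get
\[
c+\delta\le f(p_0)\le f(y)+\tfrac92(N+1)\tau^2\le c+14R\tau,
\]
which is impossible.

(c) Let $f:U\to\R$ be such a function. It is locally bounded from below, and by Baire's theorem it is locally bounded on a dense open set $U'\subset U$. Let $o\in U'$ and take a small rational $R$. After composing with an increasing affine map we may assume that $0\le f\le1$ on $\overline B_{4R}(o)$, and that \eqref{e:conv} holds with $V=B_{2R}(o)$ and $\lambda=1$. Redefine $f$ as $1$ outside $\overline B_{4R}(o)$. If $f(y)<f(o)$ for some $y\in\overline B_R(o)$, semicontinuity at $o$ produces a drop with rational $\delta$. So every point of $U'$ is a local minimum of the original function.

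Now let $V$ be open and let $V,\lambda$ be as in the definition of semiconvexity. Then \eqref{e:min} holds for $p\in U'\cap V$ and $z\in V$, and by semicontinuity it holds for all $p,z\in V$. Hence $|f(p)-f(z)|\le\lambda d(p,z)^2/2$ on $V$. Subdividing geodesics shows that $f$ is locally constant.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:fun}]
Let $\mathcal F(R,\delta)$ be the set of $X\in\cX$ having an $(R,\delta)$-drop at some point. It is closed by Lemma \ref{l:drop}(a). Given $(M,g)\in\mathcal M$, let $\tau$ be as in Lemma \ref{l:drop}(b) and twist $g$ along a finite $\tau/2$-dense set. By Lemma \ref{l:dist} we obtain elements of $\cX$ arbitrarily close to $M$ in which this set is $\tau$-dense. By Proposition \ref{p:crit} they are not in $\mathcal F(R,\delta)$. Since $\mathcal M$ is dense, $\mathcal F(R,\delta)$ is nowhere dense. The first assertion follows from Baire's theorem and Lemma \ref{l:drop}(c).

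For the second, let $v_K(r)$ be the volume of a ball of radius $r$ in the $n$-dimensional model space with $\Ric=K$. Let $\mathcal U_m$ be the set of $X\in\cX$ such that, for some $r<1/m$,
\[
\min_{p\in X}\mathcal H^n(B_r(p))>(1-1/m)\,v_K(r).
\]
Volumes of balls are continuous under convergence in $\cX$, \cite[Theorem 5.9]{CC}, so $\mathcal U_m$ is open. It contains $\mathcal M$, so it is dense. If $X\in\bigcap_m\mathcal U_m$, the Bishop-Gromov inequality shows that the volume density is $1$ at every point. At such points every tangent cone is $\R^n$, \cite{CC}.
\end{proof}

\section{Proof of Theorem \ref{t:set}}

We start with two ways of showing that a point belongs to a convex set.

\begin{lem}\label{l:int}
Let $g_j\to g_\infty$ in $C^2_{\rm loc}$ on a manifold $W$. Suppose that $(W,g_j)$ is an open subset of a geodesic space $X_j$, whose distance is locally that of $g_j$, and let $C_j\subset X_j$ be convex. If every point of $W$ is the limit of a sequence $y_j\in C_j$, then each compact subset of $W$ lies in $C_j$ for large $j$.
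\end{lem}

\begin{proof}
Work in a chart around $y\in W$. For large $j$, two points in a fixed small ball around $y$ are joined by a unique geodesic of $X_j$. It depends continuously on its endpoints, and it differs from the affine segment by at most a constant times the square of its length.

Take a regular simplex of full dimension, of small size $t$ and centered at $y$. Approximate its vertices by points of $C_j$. Taking geodesic cones over one vertex at a time gives a continuous map from the simplex to $C_j$, which moves points by at most $Ct^2+o(1)$. If $t$ is small and $j$ is large, a degree argument shows that the image contains a neighborhood of $y$ independent of $j$.
\end{proof}

In the next two statements $g'$ is twisted along a union of circles $\Sigma$, and $C$ is a closed convex subset of $(M,g')$. We work near one circle, of length $\ell$, and we place the origin of $x$ at a point $p$ of it.

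\begin{lem}\label{l:fill}
Let $0<t\le r_0$ and $2C_0t^2<a<\ell/2$. If $C$ contains $\{|x|\le a,\ t/2\le r\le t\}$, then $p\in C$.
\end{lem}

\begin{proof}
Let $Q=\{|x|\le a,\ r\le t\}$ and $u=r-tx^2/a^2$. If $p\notin C$, then $m=\sup_{Q\setminus C}u>0$. This value is attained at a point $y$ in the closure of $Q\setminus C$, and necessarily $0<r(y)\le t/2$ and $|x(y)|<a$. For a unit spherical vector $\xi$ at $y$ we have $du(\xi)=0$ and, by \eqref{e:unif},
\[
\Hess u(\xi,\xi)\ge\frac1t-\frac{2C_0t}a>0.
\]
So a very short Riemannian geodesic with midpoint $y$ and direction $\xi$ has both ends in the open set $\inte Q\cap\{u>m\}$, which lies in $C$. A small perturbation of it still has its ends in $C$, but has its midpoint in $Q\setminus C$. Being short, it is the only geodesic between its ends. This contradicts convexity.
\end{proof}

The \emph{momentum} of a unit speed Riemannian geodesic $\gamma$ in $\{0<r\le r_0\}$ is $P=g'(\dot\gamma,\partial_x)$. By the geodesic equation and \eqref{e:unif},
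\begin{equation}\label{e:mom}
|\dot P|=\tfrac12|(\partial_xg')(\dot\gamma,\dot\gamma)|\le C_0/2,
\end{equation}
and $P$ is constant in $\{r\le\rho\}$. In that region the half-planes $\{\theta=\text{const}\}$ are totally geodesic, with metric $e^{2\psi(r)}(dx^2+dr^2)$. For $|P|<1$ and $\theta\in\Sph$, let $\gamma_{P,\theta}$ be the curve which leaves $p$ in the half-plane of $\theta$ and satisfies
\begin{equation}\label{e:ray}
\dot x=Pe^{-2\psi},\qquad\dot r=e^{-\psi}\bigl(1-P^2e^{-2\psi}\bigr)^{1/2}
\end{equation}
for small times. We continue it as a maximal Riemannian geodesic of $M\setminus\Sigma$. We shall use three facts.

\begin{enumerate}[label=(F\arabic*)]
\item\label{f:1} A geodesic which starts at $p$, immediately enters $M\setminus\Sigma$ and has initial momentum $P\in(-1,1)$ agrees with some $\gamma_{P,\theta}$ until it returns to $\Sigma$. Indeed, if $\theta$ were not constant on an initial arc, freezing it would shorten that arc.
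\item\label{f:2} Such a geodesic cannot be extended backwards through $p$ as a geodesic. Otherwise its blow-up would be a line in \eqref{e:cone} with non-constant projection to the sharp factor, passing through the vertex. No non-constant geodesic passes through the vertex of a sharp cone.
\item\label{f:3} For fixed $\theta$, the union of the curves $\gamma_{P,\theta}$ has measure zero. Indeed, apart from $p$ it is covered by countably many smooth images of planar domains.
\end{enumerate}

The key step is the following. It says that $\Sigma$ cannot leave $C$ at a point where $C$ spreads both forwards and backwards.

\begin{pro}\label{p:cross}
Let $p\in C$ and $c\in(0,1/2)$. Let $\Theta^\pm$ be the set of $\theta\in\Sph$ such that an initial arc of $\gamma_{P,\theta}$ lies in $C$ for some $P$ with $\pm P\in[c,1-c]$. If $\Theta^+$ and $\Theta^-$ are both infinite, then $C$ contains points of $\Sigma$ with arbitrarily small $x>0$.
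\end{pro}

\begin{proof}
For each $N$ choose $2N$ distinct directions, $N$ in $\Theta^+$ and $N$ in $\Theta^-$, together with their arcs in $C$. By Lemma \ref{l:path}(c) we can choose $r_N\to0$ so that these arcs reach the radius $Nr_N$, and so that $\Psi_{s(r_N)}$ maps each of the two families onto an $\varepsilon_N$-dense subset of $\Sph$, with $\varepsilon_N\to0$. Let $C_N$ be the set $C$ in the coordinates \eqref{e:blow}.

Fix $r>0$ and $\omega\in\Sph$. By \eqref{e:ray}, along our arcs $dx/dr$ tends to $P/\sqrt{1-P^2}$ at $p$, uniformly in $P$. Hence every subsequence has a further subsequence along which points of $C_N$ converge to $(x^+,r,\omega)$ and to $(x^-,r,\omega)$, for some $x^+\ge cr$ and $x^-\le-cr$. Join these points by geodesics in $C_N$. Their lengths tend to $x^+-x^-$, and the metric is a product up to a factor tending to $1$. So they converge to the segment $[x^-,x^+]\times\{(r,\omega)\}$.

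Thus every point of $\{|x|<cr\}$ is a limit of points of $C_N$. We apply Lemma \ref{l:int} on a relatively compact open part of this set. Returning to the original coordinates, for large $N$ we get
\[
\{|x|\le cr_N/4,\ r_N/2\le r\le r_N\}\subset C.
\]
Lemma \ref{l:fill}, with $t=r_N$ and $a=cr_N/8$, now shows that $C$ contains the point of $\Sigma$ with $x=cr_N/8$ for large $N$.
\end{proof}

Convex sets of intermediate dimension are excluded by a known genericity statement, see \cite{MW,LP}. We include a short proof of the local version that we need.

\begin{lem}\label{l:tg}
On a closed $n$-manifold, the metrics having no totally geodesic submanifold (complete or not) of dimension between $2$ and $n-1$ are $C^\infty$-dense.
\end{lem}

\begin{proof}
Let $E$ be the manifold of quadruples $(p,u,w,\nu)$, where $u,w\in T_pM$ are independent and $\nu\ne0$ is a covector annihilating both. Then $\dim E<4n$. A submanifold as in the statement gives a point of $E$ at which all the functions
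\[
F_i=\nu\bigl((\nabla^i_{u,\dots,u}\mathrm{Rm})(w,u)u\bigr),\qquad i=0,\dots,4n-1,
\]
vanish. Choose a function $y$ with $y(p)=0$, $dy(u)=1$ and $dy(w)=dy(\nu^\sharp)=0$, and a symmetric tensor $B$ with $B(w,\nu^\sharp)=1$. Varying the metric in the direction $y^{i+2}B$ changes $F_i$ at a non-zero rate, and does not change $F_0,\dots,F_{i-1}$.

Take a finite-dimensional family of metrics around the given one whose variations realize all $(4n+1)$-jets at all points. By the above, $(F_i)_i$ is a submersion on the product of the parameter space and $E$. Its zero set has codimension $4n>\dim E$, so it projects to a null set of parameters.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:set}]
Let $\mathcal L$ be the class of points, compact intervals and circles. It is closed in the Gromov-Hausdorff topology. For $X\in\cX$ and $\varepsilon>0$, let $\mathcal C_\varepsilon(X)$ be the family of closed convex sets $C\subset X$ such that
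\[
\sup_Xd(\cdot,C)\ge\varepsilon\qquad\text{and}\qquad d_{GH}(C,\mathcal L)\ge\varepsilon.
\]
These conditions and convexity pass to limits. So each $\mathcal C_\varepsilon(X)$ is compact in the Hausdorff topology, and $\mathcal G(\varepsilon)=\{X\in\cX:\mathcal C_\varepsilon(X)\neq\emptyset\}$ is closed. The conclusion of the theorem holds outside $\bigcup_m\mathcal G(1/m)$. It is therefore enough to approximate any $(M,g)\in\mathcal M$ by elements of $\cX\setminus\mathcal G(\varepsilon)$. We may assume that $g$ is as in Lemma \ref{l:tg}.

\medskip\noindent\emph{Step 1: choice of the curves.}
Let $C\in\mathcal C_\varepsilon(M,g)$. By \cite[Theorem 1.6]{CG}, a closed, connected, locally convex subset of a Riemannian manifold is a topological manifold, possibly with boundary, whose interior is smooth and totally geodesic. If $C$ had dimension $0$ or $1$ it would belong to $\mathcal L$. So it has dimension $n$, and $\inte C\ne\emptyset$. We recall the elementary fact that
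\begin{equation}\label{e:star}
\text{a short geodesic from $p\in C$ to $q\in\inte C$ lies in $\inte C$, except possibly for $p$.}
\end{equation}

Call an embedded arc $\beta:[0,1]\to M$ \emph{oblique} for $C$ if $\beta(0)\in\inte C$, $\beta(1)\notin C$, and there are points $q^\pm\in\inte C$ off the arc with the following property. The arc and the points $q^\pm$ lie in an open ball of radius less than the convexity radius of $g$, and for each $t$ the unit vector $w^\pm$ pointing from $\beta(t)$ to $q^\pm$ satisfies
\[
0<\pm\, g\bigl(w^\pm,\dot\beta/|\dot\beta|\bigr)<1.
\]

Such an arc exists. Take a small open ball $B\subset\inte C$ whose boundary touches $\partial C$ at a point $p_0$. Let $\beta$ be a short geodesic centered at $p_0$, whose direction $T$ makes an angle $\pi/4$ with the outer normal of $B$. Then $\beta(0)\in B$, and $\beta(1)\notin C$ by \eqref{e:star}. Among the unit vectors pointing into $B$ there are $w^\pm$ with $0<\pm g(w^\pm,T)<1$. Choose $q^\pm\in B$ in these directions, and then shorten $\beta$.

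By Lemma \ref{l:int}, obliqueness persists under small Hausdorff perturbations of $C$ among closed convex sets and small $C^1$ perturbations of $\beta$. By compactness there are finitely many arcs such that each $C\in\mathcal C_\varepsilon(M,g)$ has an oblique one among them, and this remains true if the arcs are slightly perturbed. By general position we may assume that they lie on pairwise disjoint embedded circles, each contained in a coordinate ball. The union $\Sigma$ of these circles has trivial normal bundle and codimension $n-1\ge3$.

Let $g_j$ be twisted along $\Sigma$, with $\eta_j,\rho_j\to0$. By Lemma \ref{l:dist} it suffices to show that $\mathcal C_\varepsilon(M,g_j)=\emptyset$ for large $j$. Suppose not. Along a subsequence, sets $C_j\in\mathcal C_\varepsilon(M,g_j)$ converge to some $C\in\mathcal C_\varepsilon(M,g)$. Let $\beta\subset\Sigma$ be oblique for $C$, and orient $x$ along $\beta$.

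\medskip\noindent\emph{Step 2: the exit point.}
By Lemma \ref{l:int}, every compact subset of $\inte C\setminus\Sigma$ lies in $C_j$ for large $j$. Since $C_0$ does not depend on $j$, Lemma \ref{l:fill} gives $\beta(0)\in C_j$ for large $j$. Also $\beta(1)\notin C_j$ for large $j$. Let $p_j$ be the last point of $\beta$ that belongs to $C_j$. We may assume that $p_j\to p\in C$.

\medskip\noindent\emph{Step 3: geodesics from the exit point.}
Let $w^\pm$ point from $p$ to $q^\pm$, and choose $c>0$ with $\pm g(w^\pm,\partial_x)\in[4c,1-4c]$. Fix $\tau>0$ with $\tau<r_0/4$ and $C_0\tau<c$. If $\tau$ is small, then $\exp_p(\tau w^\pm)\in\inte C\setminus\Sigma$ by \eqref{e:star}. Moreover these two points have closed ball neighborhoods $B^\pm\subset\inte C\setminus\Sigma$ such that the $g$-geodesic from $p$ to any point of $B^\pm$ is unique, has length less than $3\tau/2$, and arrives with $\pm g(\dot\gamma,\partial_x)\in[3c,1-3c]$.

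For large $j$ we have $B^\pm\subset C_j$. So each $q\in B^\pm$ is the endpoint of a unit speed $g_j$-geodesic $\gamma\subset C_j$ starting at $p_j$. As $j\to\infty$, any sequence of such curves subconverges to one of the $g$-geodesics above. The convergence is $C^1$ near the final point, because $g_j\to g$ smoothly there. Hence, for large $j$ and all $q\in B^\pm$, the curve $\gamma$ has length at most $2\tau$, stays in $\{r\le r_0\}$, and arrives with $\pm P\in[2c,1-2c]$.

Follow $\gamma$ backwards from $q$ until it first meets $\Sigma$. By \eqref{e:mom} we have $\pm P\in[c,1-c]$ along the way. By \ref{f:2}, applied at the meeting point, that point is $p_j$. By \ref{f:1}, $\gamma$ is an arc of some $\gamma_{P,\theta}$ based at $p_j$. These arcs cover $B^\pm$, so by \ref{f:3} the sets $\Theta^\pm$ associated with $C_j$ and $p_j$ are infinite. Proposition \ref{p:cross} now gives points of $\beta\cap C_j$ after $p_j$, contrary to the choice of $p_j$.
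\end{proof}

\section{Proofs of Theorem \ref{t:flat} and of Corollaries \ref{c:smooth} and \ref{c:cd}}

In the collapsed case no twisting is needed, because cones whose cross-section has diameter $\pi/2$ can be placed densely. For distinct points $p_i\in\R^3$ and rational numbers $m_i>0$ consider the finite sum
\[
V(y)=1+\sum_i\frac{m_i}{|y-p_i|},
\]
and let $d_V$ be the distance on $\R^3$ induced by $V|dy|^2$. We use two standard facts on the Gibbons-Hawking ansatz, \cite{GH,LeB}. Collapsed limits of this type appear for instance in \cite{Hat}.

\begin{enumerate}[(a)]
\item If all the $m_i$ equal $m$, then $(\R^3,d_V)$ is the quotient of a complete Ricci-flat four-manifold by an isometric circle action whose orbits have length at most $4\pi m$.
\item In general, a neighborhood of $p_i$ is the quotient of a smooth Riemannian four-manifold by an isometric circle action which is free except for one fixed point $\hat p_i$, lying over $p_i$. On the tangent space at $\hat p_i$ it is the Hopf action on $\mathbb C^2$.
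\end{enumerate}

\begin{proof}[Proof of Theorem \ref{t:flat}]
We first show that each $p_i$ is critical. The argument is the classical regularization of collisions in the Kepler problem, \cite{KS}. Let $f$ be bounded, lower semicontinuous and semiconvex near $p_i$. As in Proposition \ref{p:crit}, away from $p_i$ it is continuous, and it satisfies \eqref{e:conv} along Riemannian geodesics, with length in place of distance.

A point $z$ at small distance $t$ from $p_i$ is the projection of $\exp_{\hat p_i}(t\xi)$ for some unit $\xi\in\mathbb C^2$. It is also the projection of $\exp_{\hat p_i}(-t\xi)$. Let $\zeta$ be a unit vector orthogonal to $\mathbb C\xi$. As $\tau\to0$, the direction of the orbit through $\exp_{\hat p_i}(\tau\zeta)$ tends to a direction in $\mathbb C\zeta$. So at these points there are unit horizontal vectors converging to $\xi$. For small $\tau$, the Riemannian geodesics that they generate on $[-t,t]$ are horizontal and not radial, and hence avoid $\hat p_i$. They project to Riemannian geodesics of length $2t$ whose midpoints tend to $p_i$ and whose two ends tend to $z$. Thus $f(p_i)\le f(z)+\lambda t^2/2$, and $p_i$ is critical.

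Next, $d_V$ varies continuously, locally uniformly on $\R^3\times\R^3$, when a pole is split into a fixed number of nearby poles with the same total mass, or when finitely many poles are added with masses tending to zero. Indeed, the potentials converge locally uniformly off a finite set. Moreover $\sqrt V\le1+\sum_i(m_i/|y-p_i|)^{1/2}$, so a segment of Euclidean length $a\le1$ has length at most $C\sqrt a$, uniformly along the family. It then suffices to modify curves inside small balls around the finite set, as in Lemma \ref{l:dist}.

Splitting all poles into poles of a common small mass and using (a), we see that each $(\R^3,d_V)$ is a pointed limit of complete Ricci-flat four-manifolds. Let $\mathcal D$ be the closure of the set of all $d_V$ under locally uniform convergence. It is completely metrizable. Its elements are continuous and dominate the Euclidean distance. They are therefore proper geodesic distances inducing the usual topology, and they are again limits of Ricci-flat four-manifolds.

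By Lemma \ref{l:drop}(a), the set of $d\in\mathcal D$ having an $(R,\delta)$-drop at some $o$ with $|o|\le N$ is closed. It is nowhere dense: given $V$, add poles of very small mass on a fine net of $\{|y|\le N+R\}$ and apply Lemma \ref{l:drop}(b). Baire's theorem and Lemma \ref{l:drop}(c) complete the proof.
\end{proof}

\begin{proof}[Proof of Corollary \ref{c:smooth}]
Choose $D,v$ so that $M\in\mathcal M$. Enumerate the closed nowhere dense sets $\mathcal F(R,\delta)$ with $R,\delta$ rational, together with the sets $\mathcal G(1/m)$ if $n\ge4$. Pick $M_j\in\mathcal M$ within distance $1/j$ of $M$ and outside the first $j$ of these sets. By the stability theorem \cite[Theorem A.1.12]{CC}, $M_j$ is diffeomorphic to $M$ for large $j$, and we discard the other terms.

(a) Riemannian geodesics extend, so the $f_j$ are locally Lipschitz on $B_{3r/4}(o_j)$ with a uniform constant. Suppose that a subsequential limit $f:B_{3r/4}(o)\to[0,1]$ is not constant. Then there are a rational $R$ and points $y,o'$ with $d(y,o')<R$, $\overline B_{5R}(o')\subset B_{3r/4}(o)$ and $f(y)<f(o')$. Take $o_j'\to o'$, restrict $f_j$ to $\overline B_{4R}(o'_j)$ and extend it by $1$. This shows that $M_j\in\mathcal F(R,\delta)$ for a fixed rational $\delta$ and infinitely many $j$, a contradiction.

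(b) A subsequential limit $C\subset M$ of the $C_j$ contains a ball, so $C\notin\mathcal L$. If $C\neq M$, then $M_j\in\mathcal G(1/m)$ for a fixed $m$ and infinitely many $j$, again a contradiction.
\end{proof}

\begin{proof}[Proof of Corollary \ref{c:cd}]
The support of a $\mathsf{CD}(K',\infty)$ space is a length space, \cite[Remark 4.6]{Stu1}. Being compact, $(\supp\mu,d)$ is geodesic. So it is a closed convex subset of $X$, and Theorem \ref{t:set} applies.
\end{proof}

\end{document}
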